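# Optimal transport and first-price auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the first-price auction with independent private values and $n$ asymmetric bidders. When every distribution function is replaced by its logarithm, the auction becomes a zero-sum game between populations. Under a binding reserve price, its equilibria minimise a convex cost built from optimal transport problems. We use this structure to prove that, for risk-neutral bidders who do not bid above their values, the equilibrium is essentially unique for arbitrary bounded value distributions. No density, log-concavity or reserve price is needed. Uniqueness extends to different attitudes to risk if the reserve price binds or if $n=2$. We also obtain an $\varepsilon$-equilibrium from a single linear programme, in time polynomial in $n$ and $1/\varepsilon$ for risk-neutral bidders.

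**Keywords:** first-price auctions, asymmetric bidders, uniqueness of equilibrium, optimal transport, hidden convexity, linear programming.

## 1. Introduction

The equilibrium analysis of the first-price auction goes back to Vickrey (1961), who solved a symmetric case and already met the difficulties caused by asymmetry. When values are drawn from different distributions there is in general no formula for the bids. Existence is now well understood, through the work of Lebrun (1996), Maskin and Riley (2000), Athey (2001) and Jackson and Swinkels (2005). Two other basic questions have only partial answers: is the equilibrium unique, and can it be computed efficiently?

Uniqueness is usually studied through a system of differential equations which is singular at the lowest bid. For risk-neutral bidders with positive densities on a common interval, Lebrun (1999) proved uniqueness when a reserve price or atoms at the lower endpoint remove the singularity. Lebrun (2006) allowed different intervals, and assumed instead that the distribution functions are strictly log-concave near the highest lower endpoint. Maskin and Riley (2003) allow risk aversion, but beyond two bidders they need regular distributions and common preferences with non-increasing absolute risk aversion. Other results cover two bidders with a reserve price (Lizzeri and Persico, 2000), identical distributions (Chawla and Hartline, 2013) and finite supports (Wang, Shen and Zuo, 2020). We know of no result for arbitrary distributions.

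The standard numerical method is the backward shooting of Marshall, Meurer, Richard and Stromquist (1994), which Fibich and Gavish (2011) showed to be unstable. Wang, Shen and Zuo (2020) give a variant for finite supports. For a prescribed finite set of bids, Filos-Ratsikas, Giannakopoulos, Hollender, Lazos and Poças (2023) proved PPAD-completeness under subjective priors and asked about common priors. Chen and Peng (2023) proved hardness for a special tie-breaking rule. For uniform tie-breaking they gave an approximation scheme whose running time is not polynomial in $1/\varepsilon$. For the classical model with real bids, we know of no algorithm proved to be polynomial in both $n$ and $1/\varepsilon$.

We answer both questions for the classical risk-neutral model (Theorems 4.3 and 4.6). The method comes from the work of Blanchet and Carlier (2012) on games with a continuum of players. When the cost has the separable form $c(x,y)+\mathcal V[\nu](y)$, they view an equilibrium as an optimal transport plan and obtain it by minimising a functional. They then deduce uniqueness and a numerical scheme from a convexity which only appears after a change of variables.

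An auction has this separable form. If $G_j$ is the distribution function of the bid of $j$, a risk-neutral bidder $i$ with value $v$ minimises
$$-\log(v-b)-\sum_{j\ne i}\log G_j(b).$$
The first term is a strictly convex transport cost. The second becomes linear if we take as unknowns the measures $d\log G_j$, and a monotone strategy transports the logarithmic measure of values to that of bids. The resulting interaction is not symmetric, so it has no potential, but its sum over all bidders is constant up to ties. The duality gap of the transport problems is therefore a convex functional, and it takes the place of the potential.

We borrow several other ideas. Comparing two equilibria by exchanging their strategies is the monotonicity argument of Lasry and Lions (2007). Zero-sum polymatrix games are known to reduce to linear programmes (Bregman and Fokin, 1998; Cai, Candogan, Daskalakis and Papadimitriou, 2016). At the singular endpoint we slide one equilibrium against the other, in the spirit of Lebrun (2006), but we shift only the bids and compare winning probabilities. The preliminary facts in Proposition 2.3 and Appendix A are known in various settings (Maskin and Riley, 2000, 2003; Lebrun, 2006; Jin and Lu, 2023), and we prove them in the generality we need.

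Section 2 presents the model and its link with optimal transport. Section 3 gives the variational characterisation of equilibria. Section 4 treats uniqueness and computation, and Section 5 says what remains open. The longer proofs are in the appendices.

## 2. The auction model

There are $n\ge2$ bidders, with independent values $v_i\in[0,1]$ whose distribution functions $F_i$ are arbitrary. The reserve price is $r\in[0,1)$, and $r=0$ is allowed. Bids lie in $Y=\{-1\}\cup[r,1]$, where $-1$ means abstention. A highest bidder wins, unless all abstain, and pays her bid.

Losing has utility $0$, and winning at a price above the value has negative utility. Winning at a price $b\le v$ has utility $u_i(v-b)$. Throughout, $u_i$ is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$, with $u_i(0)=0$, $u_i(1)=1$, $u_i'>0$, and
$$\psi_i:=u_i'/u_i\quad\text{is strictly decreasing on }(0,\infty).\tag{2.1}$$

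A strategy of bidder $i$ is a joint law $\gamma_i$ of $(v_i,b_i)$ with first marginal $F_i$. These pairs are independent across bidders. We set
$$G_i(b)=\mathbb P(b_i\le b),\qquad G=\prod_iG_i,\qquad H_i(b)=\prod_{j\ne i}G_j(b)\ \ (b\ge r),\qquad H_i(-1)=0,$$
and
$$U_i(v)=\max_{b\in Y,\ b\le v}u_i(v-b)H_i(b).$$
The maximum exists because $H_i$ is upper semicontinuous. A maximiser is called a *best reply* for $v$.

**Definition 2.1.** A profile $\gamma$ is an *equilibrium* if, almost surely,

- **(E1)** each $b_i$ is a best reply for $v_i$, and in particular $b_i\le v_i$;
- **(E2)** at most one bidder $i$ satisfies $r\le\max_jb_j=b_i<v_i$.

This definition covers all tie-breaking rules at once.

**Lemma 2.2 (Relation with Bayes–Nash equilibria).** *For any tie-breaking rule, a Bayes–Nash equilibrium in which nobody bids above her value is an equilibrium. Conversely, an equilibrium is a Bayes–Nash equilibrium if ties go to a bidder of highest value. If the $F_i$ are continuous, it is one for every rule.*

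*Proof.* Let $r\le b<v$. The bid $b$ earns at most $u_i(v-b)H_i(b)$, and slightly higher bids secure nearly this amount under any rule. The supremum of attainable payoffs is thus $U_i(v)$. To attain it, a bidder must use a best reply and, if $r\le b_i<v_i$, win almost surely whenever her bid is a highest one. This gives (E1) and (E2).

Conversely, by (E2), such a bidder can only tie with bidders for whom $v_j=b_j=b_i$. She wins these ties under the first rule, and they have probability zero if the $F_j$ are continuous. ∎

### 2.1. Examples

*Risk neutrality.* The classical model is $u_i(x)=x$, so that $\psi_i(x)=1/x$. After a change of sign it also describes procurement by firms with private costs.

*Attitudes to risk.* Condition (2.1) holds for concave utilities and for all powers $x^p$, $p>0$. It allows a different utility for each bidder. One of our results assumes a common utility $u$ for which $\log\psi$ is convex. Since $-(\log\psi)'=\psi-u''/u'$, this holds whenever the absolute risk aversion $-u''/u'$ is non-increasing, and in particular under risk neutrality.

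### 2.2. Connection with optimal transport and the lowest winning bid

For $b<b'<v$ we have
$$\log\frac{u_i(v-b)}{u_i(v-b')}=\int_b^{b'}\psi_i(v-t)\,dt,\tag{2.2}$$
which is strictly decreasing in $v$. This is the Spence–Mirrlees condition for the cost $-\log u_i(v-b)$, and it forces monotone transport of values to bids. We index both by their *logarithmic rank* $s>0$:
$$\alpha_i(s)=\min\{v:F_i(v)\ge e^{-s}\},\qquad\beta_i(s)=\min\{b:G_i(b)\ge e^{-s}\}.\tag{2.3}$$
With $\Lambda_i=-\log G_i$,
$$\beta_i(s)>b\iff s<\Lambda_i(b).\tag{2.4}$$
The *lowest winning bid* is $\underline b=\inf\{b\ge r:G(b)>0\}$.

**Proposition 2.3 (Monotonicity and boundary conditions).** *Let $\gamma$ be an equilibrium.*

*(i) If $\alpha_i(s)>\underline b$, then $\beta_i(s)$ is a best reply for $\alpha_i(s)$ and $\underline b\le\beta_i(s)<\alpha_i(s)$. On $\{v>\underline b\}$, $\gamma_i$ coincides with the law of $(\alpha_i(s),\beta_i(s))$ for a standard exponential $s$. Almost surely, values $v_i\le\underline b$ have zero payoff.*

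*(ii) We have $G_i\ge F_i$, and $G_i(\underline b)>F_i(\underline b)$ for at most one bidder. If there is such a bidder, then $G(\underline b)>0$.*

*(iii) Let $\underline v$ be the largest of the lower endpoints of the supports of the $F_i$, attained by bidder $k$. If $\underline v\le r$, then $\underline b=r$. Otherwise $\underline b$ is the largest maximiser on $[r,\underline v]$ of*
$$R(b)=u_k(\underline v-b)\prod_{j\ne k}F_j(b).$$
*In particular, $\underline b$ is the same in all equilibria.*

See Appendix B.1 for the proof. The formula in (iii) is due to Maskin and Riley.

## 3. A variational approach

In this section the reserve price is *binding*, meaning that $F_i(r)>0$ for every $i$. Then $\underline b=r$, and the numbers $M_i=-\log F_i(r)$ are finite.

### 3.1. Logarithmic masses make the interaction linear

Let $\mu_i$ be the measure on $(r,1]$, of mass $M_i$, defined by $\mu_i((v,1])=-\log F_i(v)$. As in extreme value theory, the value of bidder $i$ can be seen as the highest point of a Poisson process of intensity $\mu_i$. A monotone strategy sends the highest value to the highest bid. We may therefore replace the bidder by a population $\mu_i$.

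Let $\mathcal D$ be the convex set of families $\nu=(\nu_i)$ of non-negative measures on $[r,1]$ with masses $M_i$. Given $\nu\in\mathcal D$, put
$$G_i(-1)=F_i(r),\qquad G_i(b)=\exp\big(-\nu_i((b,1])\big)\quad(b\ge r).$$
Let $\gamma^\nu_i$ be the law of the pair (2.3) for a standard exponential $s$. The maps $\alpha_i$ and $\beta_i$ send Lebesgue measure on $(0,M_i)$ to $\mu_i$ and $\nu_i$. For $s\ge M_i$ the value is at most $r$ and the bidder abstains.

Against $\gamma^\nu$, a bidder with value $v>r$ minimises $c_i(v,b)+\mathcal V_i[\nu](b)$, where
$$c_i(v,b)=\log\frac{u_i(v-r)}{u_i(v-b)}\quad(+\infty\text{ if }b\ge v),\qquad\mathcal V_i[\nu](b)=\sum_{j\ne i}\nu_j((b,1]).$$
The map $\mathcal V$ is linear. Moreover, of two different bids exactly one is the higher, so
$$\sum_i\int\mathcal V_i[\nu]\,d\nu_i=\sum_{i<j}\Big(M_iM_j-(\nu_i\otimes\nu_j)(\{b=b'\})\Big).\tag{3.1}$$
Up to ties, the total interaction cost does not depend on $\nu$.

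### 3.2. Equilibria and minimisers coincide

Let $\mathcal W_{c_i}(\mu_i,\nu_i)$ be the infimum of $\int c_i\,d\pi$ over measures $\pi$ with marginals $\mu_i$ and $\nu_i$. Let
$$\varphi_i[\nu](v)=\min_{b\in[r,1]}\{c_i(v,b)+\mathcal V_i[\nu](b)\},$$
which lies between $0$ and $\sum_jM_j$. We define
$$\mathcal J[\nu]=\sum_i\Big(\mathcal W_{c_i}(\mu_i,\nu_i)-\int\varphi_i[\nu]\,d\mu_i\Big)+\sum_{i<j}M_iM_j.$$

**Theorem 3.1 (Variational characterisation).** *Assume that the reserve price is binding. Then $\mathcal J$ is convex on $\mathcal D$, its minimum is $0$, and*
$$\nu\text{ minimises }\mathcal J\iff\gamma^\nu\text{ is an equilibrium.}$$
*Every equilibrium coincides on $\{v>r\}$ with $\gamma^\nu$ for some minimiser $\nu$.*

The proof is in Appendix B.2.

## 4. Hidden convexity, uniqueness and computation

We no longer assume a binding reserve price. The masses may then be infinite, and we need a local form of (3.1).

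### 4.1. An exchange identity

Consider two equilibria, and mark the second with tildes. Wherever the $\Lambda_i$ and $\tilde\Lambda_i$ are finite, set
$$\Delta_i=\Lambda_i-\tilde\Lambda_i,\qquad S=\sum_i\Delta_i,\qquad D_i=S-\Delta_i=\log\frac{\tilde H_i}{H_i},\qquad Q=\sum_{i<j}\Delta_i\Delta_j.$$
We write $x\vee a=\max(x,a)$.

**Lemma 4.1 (Exchange identity).** *If $a\in[\underline b,1]$ and all $\Lambda_i(a)$, $\tilde\Lambda_i(a)$ are finite, then*
$$\sum_i\int_0^\infty\big[D_i(\tilde\beta_i(s)\vee a)-D_i(\beta_i(s)\vee a)\big]\,ds=Q(a).\tag{4.1}$$

*Proof.* The functions $\Lambda_i$ and $\tilde\Lambda_i$ are monotone, right-continuous at $a$, and locally Lipschitz on $(a,1]$ by Lemma A.1. They are therefore absolutely continuous on $[a,1]$. The bracket equals
$$\int_a^1\big(\mathbf 1_{b<\tilde\beta_i(s)}-\mathbf 1_{b<\beta_i(s)}\big)D_i'(b)\,db.$$
By Fubini's theorem and (2.4), the left side of (4.1) is $-\int_a^1\sum_i\Delta_iD_i'=-\int_a^1Q'$. Finally, $Q(1)=0$. ∎

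### 4.2. Uniqueness

Apart from the truncation at $a$, the integrand in (4.1) is the sum of the two logarithmic losses that a bidder suffers by using each equilibrium bid in the other equilibrium. We can control the truncation under any one of the following hypotheses.

- **(a)** $F_i(\underline b)>0$ for all $i$. This includes binding reserve prices.
- **(b)** $n=2$.
- **(c)** All bidders have the same utility $u$, of class $C^2$ on $(0,\infty)$, and $\log\psi$ is convex. This includes risk neutrality.

**Proposition 4.2 (Sign and rigidity).** *Take $a=\underline b$ under (a), or any $a\in(\underline b,1]$ under (b) or (c). Then $Q(a)\ge0$. If $Q(a)=0$, then all $\Delta_i$ vanish on $[a,1]$.*

Under (a), the boundary conditions give $Q(\underline b)\le0$, and uniqueness follows at once. In the other cases we use the identity $2Q=S^2-\sum_i\Delta_i^2$. It shows that, where $Q>0$, one equilibrium gives every bidder a strictly higher winning probability than the other. A small shift of the bids preserves this order down to $\underline b$, where it contradicts the boundary conditions. The details are in Appendices B.3 and B.4.

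**Theorem 4.3 (Uniqueness for arbitrary distributions).** *Assume (a), (b) or (c). Any two equilibria have the same functions $G_i$ on $[\underline b,1]$, the same strategies on $\{v>\underline b\}$ and the same payoffs. In particular this holds for any number of risk-neutral bidders, any distributions $F_i$ and any reserve price.*

### 4.3. A linear programme for the equilibrium

Let $H_i^-(b)=\mathbb P(b_j<b\text{ for all }j\ne i)$. We use a strong notion of approximation: a bidder loses all ties when she follows her strategy, and wins all ties when she deviates.

**Definition 4.4.** A profile is an *$\varepsilon$-equilibrium* if, for every $i$, almost surely $b_i\le v_i$ and
$$u_i(v_i-b_i)H_i^-(b_i)\ge U_i(v_i)-\varepsilon.$$

Such a profile is an $\varepsilon$-Bayes–Nash equilibrium under every tie-breaking rule, with deviations to all real bids allowed.

Fix $K\ge2$, and put $\delta=(1-r)/K$ and $t_l=r+l\delta$. A value has *class* $k\in\{1,\dots,K-1\}$ if it lies in $(t_k,t_{k+1}]$, and class $0$ if it is at most $t_1$. Class $0$ will abstain, and class $k$ will use bids $t_l$ with $0\le l<k$. The programme has two sets of data.

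- Positive masses $m_{ik}$, $k\ge1$, with sums $\hat M_i$. They define a law $\hat p_i$ on classes, which gives $\{0,\dots,k\}$ the probability $\exp(-\sum_{k'>k}m_{ik'})$.
- Costs $c_{ikl}$ within $\sigma$ of $-\log u_i((k-l)\delta)$, such that
$$c_{ikl}+c_{ik'l'}>c_{ikl'}+c_{ik'l}\qquad\text{for }l'<l<k<k'.\tag{4.2}$$

The exact costs satisfy (4.2), by (2.2). The unknowns are $\pi_{ikl}\ge0$ and $\varphi_{ik}\in\mathbb R$. We abbreviate
$$\nu_{il}=\sum_k\pi_{ikl},\qquad V_{il}=\sum_{j\ne i}\Big(\tfrac12\nu_{jl}+\sum_{l'>l}\nu_{jl'}\Big).$$
The discrete version of the minimisation of $\mathcal J$ is
$$\begin{aligned}&\text{minimise}&&\sum_{i,k,l}c_{ikl}\pi_{ikl}-\sum_{i,k}m_{ik}\varphi_{ik}+\sum_{i<j}\hat M_i\hat M_j\\&\text{subject to}&&\sum_l\pi_{ikl}=m_{ik},\qquad\varphi_{ik}\le c_{ikl}+V_{il}\quad(l<k).\end{aligned}\tag{LP}$$

Let $\omega$ be a common modulus of continuity of the $u_i$ on $[0,1]$.

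**Proposition 4.5 (Solutions give approximate equilibria).** *The value of* (LP) *is $0$. For any solution, $\pi_i$ is the image of Lebesgue measure on $(0,\hat M_i)$ under a pair of non-increasing maps $s\mapsto(k_i(s),l_i(s))$.*

*Draw a standard exponential $s$. Assign class $k_i(s)$ and bid $t_{l_i(s)}$ if $s<\hat M_i$, and class $0$ and abstention otherwise. This defines a joint law $\hat\gamma_i$ whose class marginal is $\hat p_i$.*

*Let $\gamma$ be any profile in which each class uses only bids that it uses under $\hat\gamma_i$. Let $\tau$ be the sum over $i$ of the total variation distances between the bid laws of $\gamma_i$ and $\hat\gamma_i$. Then $\gamma$ is an $\varepsilon$-equilibrium with*
$$\varepsilon=3\omega(\delta)+4\sigma+2\tau.$$

**Theorem 4.6 (Computation in polynomial time).** *Let the bidders be risk neutral, let $\varepsilon\in(0,1)$ and $K=\lceil8/\varepsilon\rceil$. Given the numbers $F_i(t_l)$ to $O(\log(n/\varepsilon))$ bits, an $\varepsilon$-equilibrium can be computed in time polynomial in $n$ and $1/\varepsilon$. The algorithm solves one linear programme with $O(n/\varepsilon^2)$ variables and constraints.*

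The scheme also recovers existence, and by uniqueness it approximates the exact equilibrium.

**Corollary 4.7 (Existence and convergence).** *Equilibria exist, and every weak limit of $\varepsilon$-equilibria with $\varepsilon\to0$ is an equilibrium. Under (a), (b) or (c), the bid distribution functions of $\varepsilon$-equilibria converge to those of the equilibrium at every $b>\underline b$.*

These results are proved in Appendices B.5 and B.6.

## 5. Concluding remarks

### 5.1. The scope of the uniqueness theorem

Overbidding must be excluded, and the bids of values at most $\underline b$ cannot be determined. Here is a classical example (Blume, 2003; see also Kaplan and Zamir, 2015). Take $r=0$ and two risk-neutral bidders with known values $1$ and $1/2$. For $p\in[1/2,1)$ and $0<\eta\le1-p$, let the first bid $p$ and the second bid uniformly on $[p-\eta,p]$. This is a Nash equilibrium. Only $p=1/2$ avoids overbidding, and $\eta$ remains free.

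One case is not settled here. If $n\ge3$, some $F_i(\underline b)$ vanishes and (c) fails, we do not know whether the equilibrium is unique. The proof uses (c) only through Lemma A.2.

### 5.2. Coarse sets of bids

The profile of Theorem 4.6 remains an $\varepsilon$-equilibrium if bids are restricted to any set containing our grid. We make no claim for a prescribed set of bids whose mesh is much larger than $\varepsilon$. Ties then matter, and the hardness theorem of Chen and Peng (2023) shows that the tie-breaking rule can be a real obstacle. We also leave open whether the dependence on $1/\varepsilon$ can be made polylogarithmic.

## Appendix A. The auction toolbox

Fix an equilibrium. Let $\Gamma_i$ be the set of pairs $(v,b)$ such that $b$ is a best reply for $v$. Since $U_i$ is continuous and $H_i$ is upper semicontinuous, $\Gamma_i$ is closed, so it contains the support of $\gamma_i$. Let $\Sigma_i$ be the support of the law of $b_i$. By compactness, every point of $\Sigma_i$ is a best reply for some value.

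Note that $U_i(v)>0$ for $v>\underline b$. We use four elementary facts.

- **(T1)** If $(v,b),(v',b')\in\Gamma_i$ and $\underline b<v<v'$, then $b\le b'$. Otherwise, by (2.2), $v'$ would strictly prefer $b$ to $b'$.
- **(T2)** For each $a>\underline b$ there is $x_0>0$ such that $v-b\ge x_0$ whenever $(v,b)\in\Gamma_i$ and $v\ge a$. Indeed $u_i(v-b)\ge U_i(a)>0$.
- **(T3)** If $b\in\Sigma_i$ and $b>\underline b$, then $H_i$ is not constant on any interval $[b-\eta,b]$. Otherwise a lower bid would be strictly better.
- **(T4)** Almost surely, $U_i(v_i)>0$ implies $G(b_i)>0$ and $\underline b\le b_i<v_i$. Indeed $H_i(b_i)>0$ in that case, and $G_i(b_i)>0$ almost surely.

Call $b\in(\underline b,1)$ *regular* if all $\Lambda_j$ are differentiable at $b$. Put $g_j=-\Lambda_j'$ and $g=\sum_jg_j$. Let $\bar b=\min\{b\ge r:G(b)=1\}$.

**Lemma A.1 (Regularity).** *Each $\Lambda_i$ is locally Lipschitz on $(\underline b,1]$. If $b$ is regular and $(v,b)\in\Gamma_i$, then*
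$$g(b)-g_i(b)=\psi_i(v-b)>0.\tag{A.1}$$
*Every $b\in(\underline b,\bar b)$ belongs to at least two of the sets $\Sigma_j$.*

*Proof.* Fix $a>\underline b$ and take $x_0$ from (T2). Suppose that $G_i$ jumps at some $b>a$, by a factor $q>1$. By (E2) and (T4), no other $G_j$ jumps at $b$. For $j\ne i$, raising a best reply from $b'\in[b-\eta,b)$ to $b$ multiplies $H_j$ by at least $q$. For small $\eta$ it multiplies $u_j$ by at least $\exp(-\eta\psi_j(x_0/2))>1/q$. So no rival bids in $[b-\eta,b]$, which contradicts (T3). All $G_i$ are thus continuous on $(\underline b,1]$.

Now let $a\le b<b'\le\min(1,b+x_0/2)$ and fix $j$. Let $y$ be the first point of $[b,b']$ that lies in some $\Sigma_i$ with $i\ne j$, or $y=b'$ if there is none. Then $H_j$ is constant on $[b,y]$, so $\Lambda_j(b)=\Lambda_j(y)$ by (T3). If $y<b'$, the optimality of $y$ for bidder $i$ and (2.2) give
$$\Lambda_j(y)-\Lambda_j(b')\le\log\frac{H_i(b')}{H_i(y)}\le\psi_i(x_0/2)(b'-y).$$
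This is the Lipschitz bound. Equation (A.1) is the first-order condition for a best reply.

Finally let $b\in(\underline b,\bar b)$. If $b$ lay in exactly one $\Sigma_j$, (T3) would fail at $b$. If it lay in none, (T3) would fail at the first point of $\bigcup_j\Sigma_j$ above $b$. ∎

**Lemma A.2 (Payoffs decrease above the equilibrium bid).** *Assume (b) or (c). Let $a>\underline b$ and $\beta_i(s)\le a<v:=\alpha_i(s)$. Then $b\mapsto u_i(v-b)H_i(b)$ is non-increasing on $[a,v)$.*

*Proof.* By Lemma A.1, it suffices to show that $g(b)-g_i(b)\le\psi_i(v-b)$ at every regular $b\in(a,v)$ other than $\bar b$. This is clear if $b>\bar b$. If $b\in\Sigma_i$, then $b$ is a best reply for some $w$. We have $w\ge v$ by (T1) and Proposition 2.3(i), so (A.1) gives the inequality. For $n=2$ no other case occurs, by the last statement of Lemma A.1. Assume now (c).

*Step 1: the function $\Theta(b)=b+\psi^{-1}(g(b))$ is non-decreasing on $(\underline b,\bar b)$.* By (c) and (2.1), $\kappa=-\psi'/\psi$ is positive and non-increasing. Also $\psi(0+)=\infty$, because $u(0)=0$.

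Given $b_0\in(\underline b,\bar b)$, let $A=\{j:b_0\in\Sigma_j\}$ and $d=|A|-1\ge1$. Choose $(w_j,b_0)\in\Gamma_j$ for $j\in A$. Near $b_0$, the sum $\sum_{j\in A}\log H_j$ equals $d\log G$ plus a constant. Hence $\log G-\chi$ has a local maximum at $b_0$, where
$$\chi(b)=-\frac1d\sum_{j\in A}\log u(w_j-b).$$

By (T2), on any compact subinterval we have $\chi''(b_0)<C$ with $C$ independent of $b_0$. So no function of the form $\log G-Cb^2/2-\text{(affine)}$ has an interior local minimum there, and $\log G-Cb^2/2$ is concave. Taking $g$ to be the right derivative of $\log G$, the function $g-Cb$ is locally non-increasing. Also $g\ge\psi(1)$ by (A.1), so $\Theta$ is well defined.

Let $b_0$ be a regular point where $g$ is differentiable, and put $x=\psi^{-1}(g(b_0))$. By (A.1), the numbers $\psi(w_j-b_0)$, $j\in A$, are at most $g(b_0)$ and sum to $d\,g(b_0)$. Thus $w_j-b_0\ge x$, and
$$g'(b_0)\le\chi''(b_0)=\frac1d\sum_{j\in A}(\kappa\psi)(w_j-b_0)\le\kappa(x)g(b_0)=-\psi'(x).$$
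This says that $\Theta'\ge0$ almost everywhere. Since $\psi^{-1}$ is decreasing and $C^1$, the function $\Theta+C'b$ is locally non-decreasing for a suitable $C'$. The increments of $\Theta$ are therefore at least the integrals of $\Theta'$, which proves Step 1.

*Step 2.* Let $b\in(a,v)$ be regular, with $b<\bar b$ and $b\notin\Sigma_i$. Let $y$ be the largest point of $\Sigma_i$ below $b$. Then $y\ge\beta_i(s)\ge\underline b$. Moreover $y$ is a best reply for some $w\ge v$: take $w=v$ if $y=\beta_i(s)$, and use (T1) otherwise.

Suppose that $g(b)>\psi(v-b)$, that is, $\Theta(b)<v$. By Step 1, $\Theta<w$ on $(y,b)$, where $g_i=0$. So $u(w-\cdot)H_i$ is strictly increasing on $(y,b)$. It is right-continuous at $y$, which contradicts the optimality of $y$ for $w$. ∎

## Appendix B. Proofs of the results

### B.1. Proof of Proposition 2.3

We use only (T1)–(T4).

(i) The statement on zero payoffs follows from (T4). For $t\ge\underline b$ and any $x$, the events $\{v_i\le t\}$ and $\{b_i\le x\}$ are nested up to null sets. Otherwise there would be $(w,y),(w',y')\in\Gamma_i$ with $w\le t<w'$ and $\underline b\le y'\le x<y\le w$, contrary to (T1). Hence
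$$\mathbb P(v_i>t,\ b_i>x)=\min(1-F_i(t),1-G_i(x)),$$
which identifies $\gamma_i$ on $\{v>\underline b\}$.

Let $v=\alpha_i(s)>\underline b$, $b=\beta_i(s)$ and $0<\eta<v-\underline b$. By nestedness,
$$\mathbb P(v_i\le v\text{ and }b_i\le b)\ge e^{-s}>\mathbb P(v_i\le v-\eta\text{ or }b_i\le b-\eta).$$
So $(v,b)$ lies in the support of $\gamma_i$, hence in $\Gamma_i$. Then $b\ge\underline b$ by (T4), and $b<v$ because $U_i(v)>0$.

(ii) Since $b_i\le v_i$, we have $G_i\ge F_i$. By (T4),
$$G_i(\underline b)-F_i(\underline b)=\mathbb P(b_i=\underline b<v_i),$$
and $G(\underline b)>0$ if this is positive. Two such bidders would violate (E2).

(iii) Since $G\ge\prod_iF_i$, we have $\underline b\le\max(r,\underline v)$. This settles the case $\underline v\le r$. Let $\underline v>r$. By (ii), $R\le U_k(\underline v)$ on $[r,\underline v]$.

We claim that $R(\underline b)=U_k(\underline v)$. If $\underline b<\underline v$, letting $s\to\infty$ in (i) gives $(\underline v,\underline b)\in\Gamma_k$. No $j\ne k$ can have $G_j(\underline b)>F_j(\underline b)$, since (ii) would then give $G_k(\underline b)>0=F_k(\underline b)$ as well. The claim follows. If $\underline b=\underline v$, we must show that $U_k(\underline v)=0$. Otherwise $v_k-b_k$ would be bounded below by a positive constant, while $b_k\ge\underline v$ by (T4). This contradicts the definition of $\underline v$.

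Finally let $\underline b<b\le\underline v$. By (T2) there is $b'\in(\underline b,b)$ such that all values at most $b$ bid at most $b'$. Then $H_k(b')$ is positive and at least $\prod_{j\ne k}F_j(b)$. Hence $U_k(\underline v)\ge u_k(\underline v-b')H_k(b')>R(b)$. ∎

### B.2. Proof of Theorem 3.1

The transport cost is convex in $\nu_i$, because plans can be averaged. Each $\varphi_i[\nu](v)$ is a minimum of affine functions of $\nu$. So $\mathcal J$ is convex.

Put $\psi_i=+\infty$ on $(-\infty,0]$. For any plan $\pi$ between $\mu_i$ and $\nu_i$, (2.2) gives
$$\int c_i\,d\pi=\int_r^1\Big(\int_{\{b>t\}}\psi_i(v-t)\,d\pi\Big)dt.$$
The set $\{b>t\}$ has the prescribed mass $\nu_i((t,1])$. The inner integral is therefore smallest when this set carries the highest values. The monotone plan $(\alpha_i,\beta_i)$ does this for every $t$, so it is optimal. Using (3.1), we obtain
$$\mathcal J[\nu]=\sum_i\int_0^{M_i}\big[c_i(\alpha_i,\beta_i)+\mathcal V_i[\nu](\beta_i)-\varphi_i[\nu](\alpha_i)\big]ds+\sum_{i<j}(\nu_i\otimes\nu_j)(\{b=b'\}).$$

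All terms are non-negative. The first sum vanishes exactly when $\gamma^\nu$ satisfies (E1). In that case all bids in $[r,1]$ are almost surely strictly below the values. Every bidder abstains with positive probability, so (E2) then means that no two $\nu_i$ share an atom. This is the vanishing of the second sum. Thus $\mathcal J[\nu]=0$ if and only if $\gamma^\nu$ is an equilibrium.

Given any equilibrium, let all values $v\le r$ abstain. This leaves the $G_i$ unchanged on $[r,1]$, so the result is still an equilibrium. By Proposition 2.3(i) it has the form $\gamma^\nu$. Equilibria exist by Corollary 4.7, whose proof does not use the present theorem. Hence $\min\mathcal J=0$. ∎

### B.3. Proof of Proposition 4.2

Fix $i$ and $s$, and put $x=\beta_i(s)\vee a$ and $\tilde x=\tilde\beta_i(s)\vee a$. If both equal $a$, the integrand of (4.1) is zero. Otherwise $v=\alpha_i(s)$ exceeds both, by Proposition 2.3(i). Set
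$$f(b)=\log\big(u_i(v-b)H_i(b)\big),\qquad\tilde f(b)=\log\big(u_i(v-b)\tilde H_i(b)\big).$$
Since $\tilde f-f=D_i$,
$$D_i(\tilde x)-D_i(x)=[f(x)-f(\tilde x)]+[\tilde f(\tilde x)-\tilde f(x)].\tag{B.1}$$

If $\beta_i(s)\ge a$, which is automatic when $a=\underline b$, then $x$ maximises $f$. If $\beta_i(s)<a$, then $x=a$ and $f$ is non-increasing on $[a,v)$ by Lemma A.2. In both cases the first bracket is non-negative, and by symmetry so is the second. Hence $Q(a)\ge0$.

Suppose that $Q(a)=0$. Then both brackets vanish for almost every $s$ at which they are defined. Take such an $s$ for which $x>a$ and $x$ is regular for both equilibria. Then $f'(x)=0$. If $\tilde\beta_i(s)\ge a$, the point $x$ also maximises $\tilde f$. Otherwise $\tilde f$ is non-increasing on $[a,x]$ with equal values at the ends, hence constant there. Either way $\tilde f'(x)=0$, so $D_i'(x)=0$.

By (2.4), the image of Lebesgue measure under $\beta_i$ has density $g_i$ on $(a,1]$. Thus $D_i'=0$ almost everywhere on $\{b>a:g_i(b)>0\}$. By symmetry the same holds for $\tilde g_i$.

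For $b>a$, let $A=\{i:g_i(b)+\tilde g_i(b)>0\}$. For almost every $b$, we have $\Delta_i'=0$ if $i\notin A$ and $\Delta_i'=S'$ if $i\in A$. Summing gives $S'=|A|S'$. But $|A|\ne1$, since by (A.1) a bidder with positive density has a rival with positive density. So $S'=0$, and all $\Delta_i'$ vanish almost everywhere. As $\Delta_i(1)=0$, the conclusion follows. ∎

### B.4. Proof of Theorem 4.3

By Proposition 2.3 and right-continuity, it suffices to show that all $\Delta_i$ vanish on $(\underline b,1]$. We may assume $\underline b<1$.

Under (a), write
$$\Delta_i(\underline b)=\log\frac{\tilde G_i(\underline b)}{F_i(\underline b)}-\log\frac{G_i(\underline b)}{F_i(\underline b)}.$$
By Proposition 2.3(ii), at most one of these $n$ numbers is positive and at most one is negative. So $Q(\underline b)\le0$, and Proposition 4.2 concludes.

Assume now (b) or (c). Let $a_0$ be the infimum of those $a\in(\underline b,1]$ such that all $\Delta_i$ vanish on $[a,1]$. Suppose, for a contradiction, that $a_0>\underline b$. By continuity, $\Delta_i(a_0)=0$ for all $i$.

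*Step 1: the equilibria are ordered.* By Proposition 4.2, $Q>0$ on $(\underline b,a_0)$. Hence $S^2>\sum_i\Delta_i^2$ there, and $S$ has constant sign. Exchanging the equilibria if necessary, we may assume $S>0$. Then
$$D_i=S-\Delta_i>0\quad\text{on }(\underline b,a_0),\text{ for every }i.$$

*Step 2: the shift.* Fix $a_1\in(\underline b,a_0)$. By continuity there is $a_2\in(a_1,a_0)$ such that, for each $i$,
$$\Lambda_i(a_1)=\Lambda_i(a_0)\qquad\text{or}\qquad\Lambda_i(a_2)<\Lambda_i(a_1).\tag{B.2}$$
For $0<h<a_1-\underline b$ and $y>\underline b+h$, put
$$\Delta_i^h(y)=\Lambda_i(y)-\tilde\Lambda_i(y-h),\qquad D_i^h(y)=\sum_{j\ne i}\Delta_j^h(y)=\log\frac{\tilde H_i(y-h)}{H_i(y)}.$$
By Step 1 and uniform continuity, we can fix $h,\eta>0$ such that $D_i^h>\eta$ on $[a_1,a_2]$ for all $i$.

*Step 3: the inequalities $D_i^h>\eta$ hold on all of $(\underline b+h,a_2]$.* If not, there is a largest $y\in(\underline b+h,a_1)$ at which $\min_jD_j^h(y)=\eta$. Let $i$ attain the minimum. Since
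$$(n-1)\sum_j\Delta_j^h(y)=\sum_jD_j^h(y)\ge n\eta,$$
we get $\Delta_i^h(y)\ge\eta/(n-1)>0$. That is, $\tilde\Lambda_i(y-h)<\Lambda_i(y)$.

We also have $\Lambda_i(a_2)<\Lambda_i(y)$. This is clear in the second case of (B.2). In the first case,
$$\Lambda_i(a_2)=\Lambda_i(a_0)=\tilde\Lambda_i(a_0)\le\tilde\Lambda_i(y-h)<\Lambda_i(y).$$
We may thus choose $s$ with $\max(\tilde\Lambda_i(y-h),\Lambda_i(a_2))<s<\Lambda_i(y)$. By (2.4),
$$\tilde\beta_i(s)\le y-h,\qquad z:=\beta_i(s)\in(y,a_2].$$

Let $v=\alpha_i(s)>z$. We use in turn Lemma A.2 for the second equilibrium, the monotonicity of $\psi_i$, and the optimality of $z$ in the first equilibrium:
$$\log\frac{\tilde H_i(z-h)}{\tilde H_i(y-h)}\le\int_y^z\psi_i(v-t+h)\,dt\le\int_y^z\psi_i(v-t)\,dt\le\log\frac{H_i(z)}{H_i(y)}.$$
So $D_i^h(z)\le D_i^h(y)=\eta$, which contradicts the choice of $y$.

*Step 4: the boundary.* Let $y\downarrow\underline b+h$ in Step 3. For every $i$,
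$$\tilde H_i(\underline b)\ge e^\eta H_i(\underline b+h)>H_i(\underline b+h)\ge\prod_{j\ne i}F_j(\underline b).$$
So every bidder has a rival $j$ with $\tilde G_j(\underline b)>F_j(\underline b)$. There are then at least two such bidders $j$, contrary to Proposition 2.3(ii). ∎

### B.5. Proofs of Proposition 4.5 and Theorem 4.6

*Proof of Proposition 4.5.* Because ties are counted with weight $1/2$, we have exactly $\sum_{i,l}\nu_{il}V_{il}=\sum_{i<j}\hat M_i\hat M_j$. On the feasible set the objective is therefore
$$\sum_{i,k,l}\pi_{ikl}\,(c_{ikl}+V_{il}-\varphi_{ik})\ge0.$$

Consider the finite game whose players are the pairs $(i,k)$, with mixed strategies $\pi_{ik\cdot}/m_{ik}$. Player $(i,k)$ has expected cost $c_{ikl}+V_{il}$ for action $l$, and this cost does not involve her own strategy. A Nash equilibrium of this game, with $\varphi_{ik}$ the minimal costs, has objective $0$. So the value is $0$. In any solution, $\pi_{ikl}>0$ then implies that $l$ minimises $c_{ikl}+V_{il}$.

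Suppose that $\pi_{ikl}$ and $\pi_{ik'l'}$ are positive, with $k<k'$ and $l'<l$. Adding the two optimality inequalities contradicts (4.2). So $\pi_i$ has monotone support, and listing its points in decreasing order gives the maps $k_i,l_i$. The class marginal of $\hat\gamma_i$ is then $\hat p_i$. Under $\hat\gamma$, the probability that all rivals of $i$ bid at most $t_l$ is
$$\hat H_l=\exp\Big(-\sum_{j\ne i}\sum_{l'>l}\nu_{jl'}\Big).$$
The probability that they all bid less than $t_l$ is $\hat H_{l-1}$, including for $l=0$. Thus
$$P_l:=e^{-V_{il}}=\sqrt{\hat H_{l-1}\hat H_l}.$$

Fix a class $k\ge1$ and write $\omega=\omega(\delta)$. Put $a_l=u_i((k-l)\delta)$ for $l\le k$, and $T=\max_{l\le k}a_lP_l\le1$. For every $l<k$,
$$a_l\hat H_l\le a_{l+1}P_{l+1}+\omega\le T+\omega.\tag{B.3}$$
If $\pi_{ikl}>0$, then $a_lP_l\ge e^{-2\sigma}T$. The inequality $2P_l\le\hat H_{l-1}+\hat H_l$ and (B.3) give
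$$a_l\hat H_{l-1}\ge2a_lP_l-a_l\hat H_l\ge T-4\sigma-\omega.\tag{B.4}$$

Let $v\in(t_k,t_{k+1}]$ and let the rivals play $\hat\gamma$. By (B.4), each bid used by class $k$ earns at least $T-4\sigma-\omega$ even if all ties are lost. If all ties are won, a best reply can be taken on the grid, and by (B.3) it earns at most $T+2\omega$. Replacing $\hat\gamma$ by $\gamma$ changes each of these payoffs by at most $\tau$. Finally, class $0$ can earn at most $\omega$. This gives the stated $\varepsilon$. ∎

*Proof of Theorem 4.6.* Here $\omega(\delta)=\delta\le1/K$. For the exact costs, the two sides of (4.2) differ by
$$\log\Big(1+\frac{(k'-k)(l-l')}{(k-l)(k'-l')}\Big)\ge\frac1{2K^2}.$$
Rational approximations within $\sigma=1/(10K^2)$ therefore still satisfy (4.2).

From the data, estimate the law of the class of $v_i$ within $1/(3nK)$ in total variation. Mix it with the uniform law, with weight $1/(3nK)$, so that every class has probability at least $1/(3nK^2)$. Take as $m_{ik}$ the increments of the logarithm of its distribution function, rounded to $O(\log(nK))$ bits. We can do this so that the $m_{ik}$ are positive, each $\hat p_i(k)$ is at least $1/(6nK^2)$, and $\hat p_i$ is within $1/(nK)$ of the true law.

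The programme (LP) now has $O(nK^2)$ variables and constraints, with coefficients of $O(\log(nK))$ bits. It can be solved in polynomial time (Khachiyan, 1979).

Let each class bid according to its conditional law under $\hat\gamma_i$, rounded within $1/(nK)$ in total variation without enlarging its support. This takes polynomial time, thanks to the lower bound on $\hat p_i(k)$. Then $\tau\le2/K$, and Proposition 4.5 gives an error of at most $3/K+4\sigma+4/K\le8/K\le\varepsilon$. ∎

### B.6. Proof of Corollary 4.7

Apply Proposition 4.5 with exact costs, large $K$, and $\hat p_i$ close to the true law of the class. This gives $\varepsilon$-equilibria for every $\varepsilon>0$. The set of profiles is weakly compact. So let $\gamma^N$ be $\varepsilon_N$-equilibria, with $\varepsilon_N\to0$, converging weakly to $\gamma$.

*(E1).* Let $(v,b)$ lie in the support of $\gamma_i$. It is a limit of points $(v^N,b^N)$ that satisfy the inequalities of Definition 4.4, so $b\le v$. By weak convergence and right-continuity, $\limsup H_i^N(b^N)\le H_i(b)$. For $r\le x<x'<v$ we also have
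$$\liminf U_i^N(v^N)\ge u_i(v-x')H_i(x).$$
Letting $x'\downarrow x$ and maximising over $x$ gives $u_i(v-b)H_i(b)\ge U_i(v)$.

*(E2).* Independent bids can tie with positive probability only at a common atom. So if (E2) fails, there are $i\ne j$, $b\ge r$ and $x,p>0$ such that, under $\gamma$,
$$\mathbb P\big(b_i=b_j=b=\max_lb_l,\ \min(v_i,v_j)>b+2x\big)>2p.$$
Fix $0<\eta<x$, and let $E_i=\{|b_i-b|<\eta,\ v_i>b+2x\}$, with $E_j$ defined likewise. The open event $E_i\cap E_j\cap\{\max_lb_l<b+\eta\}$ has probability above $2p$ under $\gamma^N$ for large $N$.

On this event, one of the two bidders is not the strictly highest. For one of them, say $i$, this happens with probability above $p$. Comparing her bid on $E_i$ with the bid $b+\eta$ gives
$$\varepsilon_N\ge p\,u_i(x)-\omega(2\eta).$$
This is impossible for small $\eta$ and large $N$. So $\gamma$ is an equilibrium.

Under (a), (b) or (c), all limit points have the same $G_i$ on $(\underline b,1]$, by Theorem 4.3. These functions are continuous there by Lemma A.1, which gives the convergence. ∎
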